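\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbf X}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Fried conjecture for Reeb flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the twisted Ruelle zeta function of a Reeb flow on a closed three-manifold, with no hyperbolicity assumption. For every nondegenerate contact form and every flat unitary bundle, we show that it extends holomorphically to the half-plane $\Re s>0$. In the acyclic case we compute its limit at $s=0$. In modulus, this limit is the inverse of the Reidemeister torsion times the determinant of a linking operator on flow-invariant sections. Thus Fried's formula holds whenever there is no such section. As an application, we obtain the continuation for all nonpositively curved surfaces of genus at least two, and Fried's formula for the real analytic ones.
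\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $3$, and let $E\to M$ be a Hermitian bundle with a flat unitary connection of holonomy $\rho$. If $E$ is acyclic, that is if $H^\bullet(M;E)=0$, it has a Reidemeister torsion $\tau(E)>0$. By the theorem of Cheeger \cite{Ch} and M\"uller \cite{Mu}, this combinatorial invariant equals the analytic torsion of Ray and Singer \cite{RS}. For oriented $M$, and in our normalization, this reads
\begin{equation}\label{e:CM}
\tau(E)=\det(\Delta_0)^{3/2}\det(\Delta_1)^{-1/2},
\end{equation}
where $\Delta_j$ is the Hodge Laplacian on $E$-valued $j$-forms.

Fried \cite{Fr2} proposed to recover the torsion from the closed orbits of a flow. Suppose that the flow is \emph{nondegenerate}: for every closed orbit $\gamma$, primitive or not, $1$ is not an eigenvalue of the linearized Poincar\'e map $P_\gamma$. Let $\ell_\gamma$ be the period and $m_\gamma$ the multiplicity of $\gamma$. The \emph{twisted Ruelle zeta function} is formally
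\begin{equation}\label{e:zeta}
\zeta(s)=\exp\sum_\gamma\frac{\sgn\det(1-P_\gamma)}{m_\gamma}\,\Tr\rho(\gamma)\,e^{-s\ell_\gamma}.
\end{equation}
The first factor in each term is the Fuller index \cite{Fu}. For an Anosov flow, \eqref{e:zeta} is the Euler product studied in \cite{DGRS}. Fried's formula is the identity
\begin{equation}\label{e:fried}
|\zeta(0)|^{-1}=\tau(E).
\end{equation}
He proved it for geodesic flows of hyperbolic manifolds \cite{Fr1}. He then suggested \cite[p.~66]{Fr2} that, in any dimension, it might hold for all real analytic contact flows.

Much is now known for homogeneous flows and for uniformly hyperbolic flows. Locally symmetric spaces were treated by Moscovici--Stanton \cite{MS} and Shen \cite{Sh}. For smooth Anosov flows, $\zeta$ is meromorphic by Giulietti--Liverani--Pollicott \cite{GLP} and Dyatlov--Zworski \cite{DZ1}. In dimension $3$, its order at $0$ was found in \cite{DZ2} for contact flows and trivial $E$. Building on \cite{SM}, Dang, Guillarmou, Rivi\`ere and Shen \cite{DGRS} proved \eqref{e:fried} for volume preserving Anosov flows in dimension $3$, under a condition on $b_1(M)$ or on the holonomy. Later work includes \cite{CD,HT}, the extension to pseudo-Anosov flows by J\'ez\'equel and Zung \cite{JZ}, and counterexamples on unit tangent bundles of negatively curved three-manifolds by Becker and Lawton \cite{BL}.

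A general contact flow is far from these classes. It may have elliptic islands, invariant tori and homoclinic tangencies, and the number of periodic orbits of an area preserving system may grow faster than any exponential \cite{As}. So even the convergence of \eqref{e:zeta} is in question; for such flows it has been studied as a formal series \cite{Hu}. The purpose of this article is to continue $\zeta$ up to $s=0$ for Reeb flows in dimension $3$, and to determine when \eqref{e:fried} holds.

\section{Statement of the main results}

Let $\alpha$ be a smooth contact form on $M$, with Reeb field $X$ and flow $\varphi_t$. We write $\C_+=\{\Re s>0\}$. Let $\mathscr C$ be the set of contact forms whose closed orbits fill a set of zero volume, with the $C^\infty$ topology. It contains the nondegenerate forms, which are dense among all contact forms. It also contains every real analytic form, unless all its orbits are closed.

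\begin{theo}\label{t:1}
Let $\alpha$ be nondegenerate and let $E$ be a flat unitary bundle. For $\Re s$ large, the series in \eqref{e:zeta} converges in the following sense: if $\chi\in C_c^\infty(\R)$ equals $1$ near $0$, the sum with weights $\chi(\ell_\gamma/T)$ has a limit as $T\to\infty$, independent of $\chi$. The resulting function $\zeta_\alpha$ extends holomorphically to $\C_+$. Moreover, $\alpha\mapsto\zeta_\alpha$ extends to a continuous map $\mathscr C\to\operatorname{Hol}(\C_+)$.
\end{theo}

The half-plane cannot be enlarged: for an irrational ellipsoid and trivial $E$, one has $\zeta(s)=(1-e^{-as})^{-1}(1-e^{-bs})^{-1}$. For degenerate $\alpha\in\mathscr C$, we take the continuous extension as the definition of $\zeta_\alpha$. If $\alpha$ is Morse--Bott, this is Fried's series built from the Fuller indices of the families of closed orbits. Indeed, the standard perturbations of $\alpha$ have a bounded number of closed orbits below any given period.

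To describe the value at $0$, let $\Pi$ be the orthogonal projector of $L^2(M;E)$ onto the flow-invariant sections, and assume that $E$ is acyclic. If $f$ is invariant, the two-form $f\,d\alpha$ is closed, hence equal to $d\beta$ for some $\beta$. We set
\[
\Lk f=\Pi\big(\beta(X)\big),
\]
which does not depend on the choice of $\beta$. This is a twisted version of Arnold's asymptotic linking form \cite{Ar}. For the metric of \S\ref{s:metric}, we have $\Lk=\Pi K\Pi$ with $Kf=\iota_Xd^*\Delta^{-1}(f\,d\alpha)$, and we will see that $K$ is self-adjoint and Hilbert--Schmidt. Let $K^r$ be obtained by multiplying its kernel by a smooth function with values in $[0,1]$, which vanishes near the diagonal and equals $1$ at distance $\geq r$ from it. We define
\begin{equation}\label{e:detLk}
\det(1-\Lk)=\det{}_2(1-\Lk)\,\exp\Big(-\lim_{r\to0}\Tr(\Pi K^r)\Big),
\end{equation}
where $\det_2(1-A)=\det((1-A)e^A)$. The limit exists for $\alpha\in\mathscr C$ by Lemma~\ref{l:limit}. If $\Pi$ has finite rank, \eqref{e:detLk} is the usual determinant.

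Below, $s\to0^+$ means that $s\to0$ in a sector $|\arg s|\leq\theta<\pi/2$.

\begin{theo}\label{t:2}
Let $\alpha\in\mathscr C$ and let $E$ be flat, unitary and acyclic. Then $\zeta_\alpha(s)$ has a limit as $s\to0^+$, and
\[
|\zeta_\alpha(0^+)|=\tau(E)^{-1}\,|\det(1-\Lk)|.
\]
In particular, Fried's formula $|\zeta_\alpha(0^+)|^{-1}=\tau(E)$ holds if $E$ has no nonzero flow-invariant $L^2$ section.
\end{theo}

The hyperbolicity of \cite{DGRS} is thus replaced by a twisted form of ergodicity. The determinant cannot be omitted: in \S\ref{s:sol} we compute it for a real analytic contact form that violates \eqref{e:fried}.

For the trivial bundle, the closed orbits of an ergodic flow determine the contact volume.

\begin{theo}\label{t:3}
Suppose that $b_1(M)=0$ and that the Reeb flow is ergodic for $\alpha\wedge d\alpha$. Then $\alpha\in\mathscr C$ and, for $E=\C$,
\[
\lim_{s\to0^+}|s^2\zeta_\alpha(s)|=\frac{|H_1(M;\Z)|}{\int_M\alpha\wedge d\alpha}.
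\]
\end{theo}

For Anosov flows, the order of this pole was found in \cite{DZ2}. Our last result concerns the geodesic flows closest to the Anosov ones.

\begin{theo}\label{t:4}
Let $(\Sigma,g)$ be a closed oriented surface of genus at least $2$ with nonpositive curvature, and let $\rho$ be a unitary representation of $\pi_1(S\Sigma)$. Choose one closed geodesic $\gamma$ in each primitive free homotopy class of $\Sigma$. Then
\[
\zeta(s)=\prod_\gamma\det\big(1-\rho(\gamma)e^{-s\ell_\gamma}\big)
\]
extends holomorphically to $\C_+$. If $g$ is real analytic and $\rho$ is acyclic, then $|\zeta(0^+)|^{-1}$ is the Reidemeister torsion of $(S\Sigma,\rho)$.
\end{theo}

The proofs rest on the following observation. The operator
\begin{equation}\label{e:ds}
d_s=d+s\,\alpha\wedge{}-s\,d\alpha\wedge(\X+s)^{-1}\iota_X,
\end{equation}
where $\X$ is the Lie derivative along $X$, satisfies $d_s^2=0$, and $1/\zeta(s)$ is formally the torsion of this complex. In dimension $3$, the resolvent in \eqref{e:ds} acts only on sections of $E$. So for every $s\in\C_+$, the operator $d_s$ is a bounded perturbation of $d$, whatever the dynamics. Its limit at $s=0$ is given by the mean ergodic theorem.

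Several ideas come from earlier work. Writing a weighted Lefschetz zeta function as a determinant built from a chain homotopy is the method of kneading determinants \cite{BR,Ba}. Traces of a chain contraction against the variation of the differential appear in \cite{CD}, and our use of flat traces follows \cite{DZ1}. The last term of \eqref{e:ds} is reminiscent of Rumin's complex \cite{Ru}. Lemma~\ref{l:w} is a form of Arnold's estimate for the linking of nearby orbits \cite{Ar}.

\subsection*{Organisation of the article}
Section~\ref{s:prelim} collects the analytic tools. In section~\ref{s:complex}, we attach to \eqref{e:ds} a determinant $\Xi$ which is holomorphic in $\C_+$. In section~\ref{s:trace}, we compare $\Xi$ with $\zeta$ for $\Re s$ large. Theorems~\ref{t:1}--\ref{t:3} are proved in section~\ref{s:proofs}. Section~\ref{s:examples} contains the proof of Theorem~\ref{t:4} and an example.

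\subsection*{Conventions}
$\Omega^j$ is the space of $E$-valued $j$-forms, $d$ is the twisted exterior derivative and $H^k$ denotes Sobolev spaces. A dot stands for $\partial_s$. Pseudodifferential operators are classical. Unless stated otherwise, constants are locally uniform in $\alpha$.

\section{Geometric and analytical preliminaries}\label{s:prelim}

\subsection{Adapted metrics and the Witten operator}\label{s:metric}

Orient $M$ by $\alpha\wedge d\alpha$, and choose a metric such that $|\alpha|=1$ and $*\alpha=d\alpha$. This choice can be made to depend continuously on $\alpha$. Then $X$ is dual to $\alpha$, its orbits are unit speed geodesics, the volume form is $\alpha\wedge d\alpha$, and $d^*\alpha=0$. Fix $t_0\in(0,1)$ smaller than the injectivity radius. All closed orbits have period larger than $t_0$.

Let $\X=d\iota_X+\iota_Xd$ and $R_s=\int_0^\infty e^{-st}e^{-t\X}dt$. The group $e^{-t\X}$ is unitary on $L^2(M;E)$. On this space, $R_s$ is therefore holomorphic in $\C_+$, with norm at most $1/\Re s$. By the spectral theorem,
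\begin{equation}\label{e:ergodic}
sR_s\to\Pi\quad\text{strongly as }s\to0^+.
\end{equation}

We say that a holomorphic family of operators $A(s)$ has \emph{order $m$} if, for each $k$, there are $\sigma,C,N$ such that
\[
\|A(s)\|_{H^k\to H^{k-m}}\leq C|s|^N\qquad\text{for }\Re s>\sigma.
\]
Identities between such families are understood on each Sobolev space, for $\Re s$ large. On forms of any degree, $R_s$ has order $0$. A family of order less than $-3$ is of trace class, with polynomially bounded trace norm.

Set $c=\alpha\wedge{}+\iota_X$ and $D_s=d+d^*+sc$. Then
\[
D_s^2=\Delta+sB+s^2,
\]
where $B$ is a Hermitian bundle endomorphism. We have $\Re\langle s^{-1}D_s^2u,u\rangle\geq(\Re s-\|B\|)\|u\|^2$. By ellipticity, $D_s^{-1}$ is thus a family of order $-1$. It is meromorphic on $\C$, with smoothing principal parts of finite rank. We write $D_s^-:\Omega^{\odd}\to\Omega^{\even}$ for the restriction of $D_s$, and $G_s$ for its inverse.

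Let $J$ be Clifford multiplication by the volume form. It equals $\pm*$ in each degree, and
\begin{equation}\label{e:J}
J=J^*=J^{-1},\qquad JD_sJ=D_{-s}.
\end{equation}

\subsection{The linking kernel}

For $f\in\Omega^0$, define
\[
K_sf=\iota_X[G_s(f\,d\alpha)]_1,
\]
where $[\cdot]_1$ is the component of degree $1$. If $E$ is acyclic, $K_s$ is holomorphic at $0$ and $K_0=K$. Since $J$ exchanges $f\alpha$ and $\pm f\,d\alpha$, \eqref{e:J} gives
\begin{equation}\label{e:adjoint}
K_s^*=K_{-s}\qquad(s\in\R).
\end{equation}

Let $r=\dist(x,y)$. If $r<t_0$, let $r^\perp$ be the length of the component of $v=\exp_x^{-1}y$ orthogonal to $X(x)$; otherwise set $r^\perp=0$. We introduce the weight
\[
w(x,y)=1+|\log r|+r^\perp/r^2.
\]

\begin{lemm}\label{l:K}
The family $K_s$ has order $-2$. It is the sum of a polynomial in $s$, whose coefficients are pseudodifferential operators of order $-2$ with kernels $O(w)$, and of a meromorphic family of order $-5$. In particular $|K_s(x,y)|\leq C_s\,w(x,y)$, where $C_s$ is locally bounded away from the poles and polynomially bounded for $\Re s$ large.
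\end{lemm}

\begin{proof}
With $L=\Delta+1$ and $B_s=sB+s^2-1$, we have
\[
D_s^{-2}=L^{-1}-L^{-1}B_sL^{-1}+L^{-1}B_sD_s^{-2}B_sL^{-1}.
\]
We insert this in $D_s^{-1}=D_sD_s^{-2}$. The third term gives a family of order $-5$, whose kernel is continuous. The second gives operators of order $-3$, whose kernels are $O(1+|\log r|)$. As $\iota_X^2=0$, the first gives $\iota_Xd^*L^{-1}(d\alpha\wedge\cdot)$. Its symbol of order $-1$ is a multiple of $\iota_X\iota_\xi d\alpha=0$.

Near the diagonal, the kernel of $d^*L^{-1}$ is $\pm(4\pi r^3)^{-1}\iota_v\mathcal P+O(1+|\log r|)$, where $\mathcal P$ is parallel transport from $y$ to $x$. Now $\mathcal P\,d\alpha(y)=d\alpha(x)+O(r)$, $\iota_X\iota_vd\alpha(x)=0$ and $\|\iota_X\iota_v\|\leq r^\perp$. So the kernel of the first term is $O(w)$.
\end{proof}

\begin{lemm}\label{l:w}
There is $C>0$ such that $\int_0^1w(x,\varphi_ty)\,dt\leq C$ for all $x,y\in M$.
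\end{lemm}

\begin{proof}
An orbit segment of length $1$ passes near $x$ a bounded number of times. Consider one passage, with minimal distance $r_0$ reached at time $t_1$. For $|t-t_1|$ small, we have $r\geq C^{-1}(r_0+|t-t_1|)$. We also have $r^\perp\leq Cr_0$, because the orbit of $x$ is a geodesic and the other orbit stays $Cr_0$-close to it. Finally $\int_\R r_0(r_0+|t|)^{-2}dt\leq2$, and the logarithm is integrable.
\end{proof}

Let $\rho_t(x):E_x\to E_{\varphi_tx}$ be parallel transport along the flow. For an operator $A$ with kernel $O(w)$, continuous off the diagonal, and for $s\in\C_+$, we set
\begin{equation}\label{e:ydef}
y_s(A)=s\int_0^\infty e^{-st}\int_M\Tr\big(A(x,\varphi_tx)\rho_t(x)\big)\,dx\,dt.
\end{equation}
By Lemma~\ref{l:w}, the integral converges absolutely, and
\begin{equation}\label{e:ybound}
|y_s(A)|\leq C|s|\big(1+1/\Re s\big)\sup(|A|/w).
\end{equation}
If $A$ is of trace class with continuous kernel, then $y_s(A)=\Tr(sR_sA)$.

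Let $V_{n,r}$ be the set of $x$ such that $\dist(x,\varphi_tx)\leq r$ for some $t\in[n,n+1]$ with $t\geq t_0$. For $t<t_0$ we have $w(x,\varphi_tx)=1+|\log t|$. Hence, for $r$ small and with $A^r$ defined like $K^r$,
\begin{equation}\label{e:cut}
|y_s(A)-y_s(A^r)|\leq C|s|\Big(r|\log r|+\sum_{n\geq0}e^{-n\Re s}\vol V_{n,r}\Big)\sup(|A|/w).
\end{equation}

\subsection{Determinants}

The determinant of a Laplace type operator is the zeta-regularized one. It is an entire function of the term of order zero.

We use the canonical trace $\TR$ of Kontsevich and Vishik \cite{KV}. In odd dimension, it is a trace on an algebra of pseudodifferential operators which contains the differential operators and the inverses of the invertible elliptic ones. It equals $\Tr$ in order less than $-3$, it commutes with differentiation in a parameter, and $\TR A^*=\overline{\TR A}$. For invertible Laplace type operators, $\partial_s\log\det A_s=\TR(\dot A_sA_s^{-1})$.

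We also use the theorem of Gohberg and Sigal \cite{GS}. Let $A(s)$ be a meromorphic Fredholm family with principal parts of finite rank, invertible at some point. Then the trace of the principal part of $\dot AA^{-1}$ at $s_0$ is $m(A)/(s-s_0)$ for an integer $m(A)$. This integer is additive under products. If $A$ is holomorphic, $m(A)\geq0$, with equality exactly when $A(s_0)$ is invertible.

It follows that there is an entire function $F$ with $F'/F=\TR(cG_s)$. For large real $s$, we have $\partial_s\log\det(D_s^2|_{\Omega^{\odd}})=2\Re\TR(cG_s)$. So we can normalize $F$ in such a way that
\begin{equation}\label{e:F}
|F(s)|^2=\det\big(D_s^2|_{\Omega^{\odd}}\big)\qquad(s\in\R).
\end{equation}
We fix its phase by requiring $F(s_1)>0$ at some large real $s_1$.

\section{A deformation of the de Rham complex}\label{s:complex}

\subsection{The complex}

Let $d_s$ be given by \eqref{e:ds}, and set $k_s=\iota_XR_s$.

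\begin{lemm}\label{l:complex}
We have
\[
d_s^2=0,\qquad d_sk_s+k_sd_s=1,\qquad\dot d_sk_s=\alpha\wedge\iota_XR_s.
\]
The last term of \eqref{e:ds} vanishes except on $\Omega^1$.
\end{lemm}

\begin{proof}
Write $d_s=a+b$, with $a=d+s\alpha\wedge$ and $b=-s\,d\alpha\wedge R_s\iota_X$. The operators $\X$ and $d\alpha\wedge$ commute with each other, with $a$ and with $\iota_X$. Moreover $a\iota_X+\iota_Xa=\X+s$. Hence
\[
a^2=s\,d\alpha\wedge,\qquad ab+ba=-s\,d\alpha\wedge,\qquad b^2=0,\qquad b\iota_X=\dot b\iota_X=\iota_Xb=0.
\]
This gives the three identities. On $\Omega^2$, the operator $b$ takes values in three-forms killed by $\iota_X$, and these vanish. On $\Omega^0$ and $\Omega^3$ it vanishes for degree reasons.
\end{proof}

Set $\delta_s=d^*+s\iota_X$ and $L_s=\Delta+s^2$. Using $d^*(f\alpha)=-\X f$ for $f\in\Omega^0$, one checks that
\begin{equation}\label{e:ghost}
\delta_sd_s=L_s\ \text{ on }\Omega^0,\qquad d_s\delta_s=L_s\ \text{ on }\Omega^3.
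\end{equation}
Define $Q_s:\Omega^1\oplus\Omega^3\to\Omega^2\oplus\Omega^0$ by
\[
Q_s(a,\phi)=(d_sa+\delta_s\phi,\ \delta_sa).
\]
This is $D_s^-$ plus the last term of \eqref{e:ds}, which is bounded on $L^2$ for $s\in\C_+$. So $Q_s:H^1\to L^2$ is a holomorphic family of Fredholm operators of index $0$ on $\C_+$.

Let $U=d\alpha\wedge:\Omega^0\to\Omega^2$ and $Z_s=sR_s\iota_X[G_s\,\cdot]_1$. Then
\begin{equation}\label{e:factor}
Q_s=(1-UZ_s)D_s^-,\qquad Y_s:=Z_sU=sR_sK_s.
\end{equation}

\begin{lemm}\label{l:inverse}
For $\Re s$ large, $Q_s$ is invertible. With $p=d_sL_s^{-1}\delta_s$ on $\Omega^1$ and $q=\delta_sL_s^{-1}d_s$ on $\Omega^2$,
\begin{equation}\label{e:inverse}
Q_s^{-1}(b,h)=\big((1-p)k_s(1-q)b+d_sL_s^{-1}h,\ L_s^{-1}d_sb\big).
\end{equation}
The family $(1-Y_s)^{-1}$ has order $0$.
\end{lemm}

\begin{proof}
By \eqref{e:ghost}, $\delta_s(1-p)=0$ and $d_s(1-q)=0$. With Lemma~\ref{l:complex}, this shows that \eqref{e:inverse} is a right inverse. The range of $Q_s$ is closed and the index is zero, so $Q_s$ is invertible.

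By \eqref{e:inverse}, $Q_s^{-1}$ has finite order. The same is then true of $(1-UZ_s)^{-1}=D_s^-Q_s^{-1}$ and of $(1-Y_s)^{-1}=1+Z_s(1-UZ_s)^{-1}U$. Since $Y_s$ has order $-2$, the identity $(1-Y_s)^{-1}=\sum_{j<N}Y_s^j+Y_s^N(1-Y_s)^{-1}$ gives the last claim.
\end{proof}

\subsection{Its determinant}

By Lemma~\ref{l:K}, $Y_s$ is Hilbert--Schmidt. For $s\in\C_+$ outside the poles of $G_s$, we set $y(s)=y_s(K_s)$ and
\begin{equation}\label{e:Xi}
\Xi(s)=\frac{F(s)}{\det(\Delta_0+s^2)^2}\;\det{}_2(1-Y_s)\;e^{-y(s)}.
\end{equation}

\begin{prop}\label{p:Xi}
For every contact form, $\Xi$ is holomorphic in $\C_+$, and its zeros are the points where $Q_s$ is not invertible. For $\Re s$ large, $\Xi'/\Xi$ is holomorphic and polynomially bounded.
\end{prop}

\begin{proof}
The denominator in \eqref{e:Xi} does not vanish in $\C_+$, and
\begin{equation}\label{e:logder}
\frac{\Xi'}{\Xi}+2\TR\big(2sL_s^{-1}|_{\Omega^0}\big)=\TR(cG_s)-y'(s)-\Tr\big(\dot Y_sY_s(1-Y_s)^{-1}\big).
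\end{equation}
The principal parts of $G_s$ and $K_s$ are smoothing, so on them $\TR$ and $y_s$ reduce to ordinary traces. Thus the principal part of the right-hand side at $s_0\in\C_+$ is the trace of the principal part of $cG_s$, minus that of $\dot Y_s(1-Y_s)^{-1}$. It equals $(m(D^-)+m(1-Y))/(s-s_0)$. The families $1-ZU$ and $1-UZ$ have the same multiplicity, so by \eqref{e:factor} the residue is $m(Q)$. This proves the first claim.

The third derivatives of $cG_s$ and of $sL_s^{-1}$ have order at most $-4$, as does $\dot Y_sY_s(1-Y_s)^{-1}$. Together with \eqref{e:ybound} and Lemma~\ref{l:K}, this gives the polynomial bound.
\end{proof}

Consequently $-\Xi'/\Xi$ is the Laplace transform of a distribution $\nu$ supported in $[0,\infty)$, and $e^{-\sigma t}\nu$ is tempered for $\sigma$ large.

\section{Comparison with the zeta function for $\Re s$ large}\label{s:trace}

\subsection{Flat traces}

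In this subsection and the next, $\alpha$ is nondegenerate. We only use it for bounded times, and no uniformity in $\alpha$ is needed.

Call a \emph{word} a finite product of factors $s$, $R_s$ and pseudodifferential operators independent of $s$. Let $\mathscr A$ be the set of families which, for every $N$, are a finite sum of words plus a family of order $-N$. This is an algebra, stable under $\partial_s$. It contains $L_s^{-1}$ and $G_s$, as one sees by iterating the resolvent identity. By \eqref{e:inverse}, it contains $Q_s^{-1}$, hence also $(1-UZ_s)^{-1}$ and $(1-Y_s)^{-1}$.

For $A\in\mathscr A$ and $\phi\in C_c^\infty(0,\infty)$, set
\[
A_\phi=\frac1{2\pi i}\int_{\Re s=\sigma}A(s)\Big(\int e^{st}\phi(t)\,dt\Big)ds,\qquad
\langle T(A),\phi\rangle=\lim_{\epsilon\to0}\Tr\big(e^{-\epsilon\Delta}A_\phi\big),
\]
where $\sigma$ is large.

\begin{lemm}\label{l:T}
The limit exists and defines a distribution $T(A)$ on $(0,\infty)$. We have
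\[
T(AA')=T(A'A),\qquad T(\dot A)=-t\,T(A).
\]
If $A$ has order less than $-3$, then $T(A)$ is the restriction to $(0,\infty)$ of the inverse Laplace transform of $\Tr A(s)$.
\end{lemm}

\begin{proof}
For a family of order less than $-3$, the limit exists and is given by the last statement. For a word without $R_s$, we have $A_\phi=0$. For $A=s^mP_0R_sP_1\cdots R_sP_j$ with $j\geq1$, and with $\psi=(-1)^m\phi^{(m)}$,
\[
A_\phi=\int_{\R_+^j}\psi(t_1+\dots+t_j)\,P_0e^{-t_1\X}P_1\cdots e^{-t_j\X}P_j\,dt_1\cdots dt_j=\int\psi(t)\,P(t)e^{-t\X}dt.
\]
Here $P(t)$ is a smooth family of pseudodifferential operators, because conjugation by $e^{-t\X}$ preserves such operators. The kernel of $P(t)e^{-t\X}$ is conormal to $\{(x,\varphi_{-t}x,t)\}\subset M\times M\times(0,\infty)$. By nondegeneracy, this submanifold is transverse to $\{(x,x,t)\}$. So the kernel can be restricted to $\{(x,x,t)\}$, and the restriction depends continuously on the family $P(t)$ \cite[Th.~8.2.4]{Ho}.

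Now insert $e^{-\epsilon\Delta}$ at any place in the word. This replaces some $P_i$ by an operator which converges to $P_i$ in the topology of operators of one order higher. Hence the limit exists, and it does not depend on the place of insertion. The same independence holds in a product of order less than $-3$, by convergence in trace norm. Since
\[
\Tr\big(e^{-\epsilon\Delta}(AA')_\phi\big)=\Tr\big((A'e^{-\epsilon\Delta}A)_\phi\big),
\]
we obtain $T(AA')=T(A'A)$ by expanding $A$ and $A'$ far enough. The formula for $T(\dot A)$ is an integration by parts in $s$.
\end{proof}

Let $T_j$ denote $T$ applied to the block acting on $\Omega^j$. Let
\[
\mu=\sum_\gamma\frac{\sgn\det(1-P_\gamma)}{m_\gamma}\Tr\rho(\gamma)\,\delta(t-\ell_\gamma).
\]
The operator $\alpha\wedge\iota_X$ projects $\Omega^{j+1}$ onto $\alpha\wedge(\Omega^j\cap\ker\iota_X)$. Guillemin's trace formula \cite{Gu}, \cite[\S2.2]{DZ1} therefore gives
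\[
T_{j+1}(\alpha\wedge\iota_XR_s)=\sum_\gamma\frac{\ell_\gamma}{m_\gamma}\,\frac{\Tr\rho(\gamma)\,\Tr\Lambda^jP_\gamma}{|\det(1-P_\gamma)|}\,\delta(t-\ell_\gamma).
\]
By Lemma~\ref{l:complex}, it follows that
\begin{equation}\label{e:guillemin}
\sum_{j=1}^3(-1)^jT_j(\dot d_sk_s)=-t\mu.
\end{equation}

\subsection{The trace formula}

\begin{prop}\label{p:trace}
If $\alpha$ is nondegenerate, then $\nu=t\mu$ on $(0,\infty)$.
\end{prop}

\begin{proof}
We compute $T(\dot QQ^{-1})$ in two ways. In this proof we drop the index $s$, so $d$ stands for $d_s$. By \eqref{e:inverse},
\begin{equation}\label{e:first}
T(\dot QQ^{-1})=T_2\big(\dot d(1-p)k(1-q)\big)+T_3(d\iota_XL^{-1})+T_0(\iota_XdL^{-1}).
\end{equation}
We use the cyclicity of $T$ and the identities $\dot dd=-d\dot d$, $dk+kd=1$ and $qd=0$. Recalling \eqref{e:ghost}, they give
\begin{align*}
T_2\big(\dot d\,p\,k(1-q)\big)&=-T_1(\dot dL^{-1}\delta\,kd)=T_1(\dot dk)-T_0(\delta\dot dL^{-1}),\\
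T_2(\dot d\,k\,q)&=-T_3(\dot d\,dk\,\delta L^{-1})=T_3(\dot dk)-T_3(\dot d\delta L^{-1}).
\end{align*}
Differentiating \eqref{e:ghost}, we get $\iota_Xd+\delta\dot d=2s$ on $\Omega^0$ and $d\iota_X+\dot d\delta=2s$ on $\Omega^3$. So \eqref{e:first} and \eqref{e:guillemin} yield
\begin{equation}\label{e:way1}
T(\dot QQ^{-1})=-t\mu+2T_0(2sL^{-1}).
\end{equation}
On the other hand, \eqref{e:factor} and cyclicity give
\begin{equation}\label{e:way2}
T(\dot QQ^{-1})=T(cG)-T(\dot Y)-T\big(\dot YY(1-Y)^{-1}\big).
\end{equation}

It remains to see that each term $T(\cdot)$ on the right of \eqref{e:way1} and \eqref{e:way2} is, on $(0,\infty)$, the inverse Laplace transform of the corresponding term of \eqref{e:logder}. For $\dot YY(1-Y)^{-1}$, this is Lemma~\ref{l:T}. For $cG$ and $2sL^{-1}$, it follows from the same lemma after three differentiations in $s$.

For $Y=sR_sK_s$ and $y(s)$, we use the decomposition of Lemma~\ref{l:K}. The part of order $-5$ is covered by Lemma~\ref{l:T}. Let $P$ be a coefficient of the polynomial part. It has order $-2$, so its kernel is a conormal function which is $O(1/r)$. By transversality, the restriction of the kernel of $e^{-t\X}P$ to $\{(x,x,t)\}$ is the locally integrable function obtained by substitution. Thus
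\[
T(R_sP)(t)=\int_M\Tr\big(P(x,\varphi_tx)\rho_t(x)\big)\,dx,
\]
which agrees with \eqref{e:ydef}.
\end{proof}

\subsection{The behaviour of $\Xi$ at infinity}

Proposition~\ref{p:trace} determines $\Xi/\zeta$ up to the exponential of a polynomial. To find $|\zeta(0^+)|$ we need the real part of its constant term. The next lemma holds for every contact form.

\begin{lemm}\label{l:infinity}
There are real numbers $a,b$ such that $\log|\Xi(\sigma)|=a\sigma^3+b\sigma+o(1)$ as $\sigma\to+\infty$.
\end{lemm}

\begin{proof}
We consider real $\sigma$ of both signs, with $|\sigma|$ large. Call a function \emph{regular} if, as $\sigma\to\pm\infty$, it equals $|\sigma|\,\mathcal L(\sigma)+o(1)$ for a single Laurent polynomial $\mathcal L$. An even regular function has no constant term at $+\infty$.

Let $u_j(x,y;\sigma)$ be the heat coefficients of $\Delta+\sigma B$, cut off to a neighbourhood of the diagonal \cite[Ch.~2]{BGV}. They are smooth in $(x,y)$ and polynomial of degree at most $j$ in $\sigma$. The first one is a scalar multiple of parallel transport, and its covariant derivative vanishes on the diagonal. The kernel of $e^{-tD_\sigma^2}$ has the expansion
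\[
e^{-t\sigma^2}(4\pi t)^{-3/2}e^{-r^2/4t}\sum_jt^ju_j(x,y;\sigma).
\]
We have $D_\sigma^2\geq\sigma^2/2$. By Duhamel's formula, truncating the expansion at a large order $N$ makes an error $O(\sigma^{-2})$ both in $\log\det D_\sigma^2$ and in the $C^1$ norm of the kernel of $D_\sigma^{-2}$.

\emph{The determinants.} Taking the Mellin transform, we find
\[
\log\det\big(D_\sigma^2|_{\Omega^{\odd}}\big)=-(4\pi)^{-3/2}\sum_{j<N}\Gamma(j-\tfrac32)\,|\sigma|^{3-2j}\int_M\Tr_{\odd}u_j(x,x;\sigma)\,dx+o(1).
\]
So this function is regular. It is also even: $J$ conjugates $D_\sigma^2$ on odd forms to $D_{-\sigma}^2$ on even forms, and $D_{-\sigma}$ conjugates the latter to $D_{-\sigma}^2$ on odd forms. Hence it has the form $a\sigma^3+b\sigma+o(1)$ at $+\infty$. The same holds for $\log\det(\Delta_0+\sigma^2)$.

\emph{The factor $\det_2$.} Integrating in $t$ gives
\begin{equation}\label{e:hadamard}
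D_\sigma^{-2}(x,y)=\sum_{j<N}|\sigma|^{1-2j}\phi_j(|\sigma|r)\,u_j(x,y;\sigma)+O_{C^1}(\sigma^{-2}).
\end{equation}
Here $\phi_0(u)=e^{-u}/4\pi u$, and for $j\geq1$ the function $\phi_j$ is a polynomial times $e^{-u}$. We apply $D_\sigma$, and we treat the term $j=0$ as in Lemma~\ref{l:K}. This gives
\[
|K_\sigma(x,y)|\leq Cr^{-1}e^{-|\sigma|r/2}+C|\sigma|^{-1}.
\]
So $K_\sigma\to0$ in Hilbert--Schmidt norm. For $\sigma>0$ we have $\|\sigma R_\sigma\|\leq1$, and therefore $\det_2(1-Y_\sigma)\to1$.

\emph{The function $y$.} For both signs of $\sigma$, set
\[
y(\sigma)=\int_0^\infty e^{-u}\int_M\Tr\big(K_\sigma(x,\varphi_{u/\sigma}x)\,\rho_{u/\sigma}(x)\big)\,dx\,du.
\]
For $\sigma>0$, this is the function in \eqref{e:Xi}. By \eqref{e:adjoint} and the change of variable $x\mapsto\varphi_{u/\sigma}x$, we have $y(-\sigma)=\overline{y(\sigma)}$. So $\Re y$ is even, and it suffices to show that $y$ is regular.

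By Lemmas~\ref{l:K} and~\ref{l:w}, the range $u\geq t_0|\sigma|$ contributes $o(1)$. In the remaining range, the orbit is a minimizing geodesic. At the pair $(x,\varphi_{u/\sigma}x)$ we therefore have
\[
|\sigma|r=u,\qquad\nabla_x\big[\phi_j(|\sigma|r)\big]=-\sigma\phi_j'(u)X(x).
\]
By \eqref{e:hadamard}, the integrand of $y$ is then, up to $O(|\sigma|^{-1})$, a finite sum of terms
\[
|\sigma|\,\sigma^m\,e^{-u}\,\psi(u)\,h(x,u/\sigma).
\]
In these terms $m\leq0$ is an integer, $h$ is smooth and independent of $\sigma$, and $\psi$ is one of the $\phi_j$ or $\phi_j'$. The terms in which $D_\sigma$ produces $\phi_0'$ or $\sigma\phi_0$ vanish, because $u_0$ preserves the degree and $\iota_X^2=0$. The remaining term with $\phi_0$ has $h(x,0)=0$. So each term is integrable at $u=0$. Taylor expansion of $h$ in $u/\sigma$ shows that $y$ is regular.
\end{proof}

\section{Proofs of Theorems \ref{t:1}, \ref{t:2} and \ref{t:3}}\label{s:proofs}

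\subsection{Proof of Theorem \ref{t:1}}

Let $\alpha$ be nondegenerate. By Proposition~\ref{p:trace}, and since $\mu=0$ on $(0,t_0)$, the distribution $\nu-t\mu$ is supported at $0$. So $e^{-\sigma t}\mu$ is tempered for $\sigma$ large. For $\Re s>\sigma$, the truncated sums therefore converge to $\log\zeta_\alpha(s)=\langle\mu,e^{-st}\rangle$. The functions $\zeta_\alpha'/\zeta_\alpha$ and $\Xi'/\Xi$ differ by a polynomial, so
\begin{equation}\label{e:main}
\zeta_\alpha(s)=e^{-P(s)}\,\Xi(s)
\end{equation}
for some polynomial $P$. Proposition~\ref{p:Xi} gives the continuation to $\C_+$.

Next, let $\alpha_i\to\alpha$ with $\alpha\in\mathscr C$. We claim that $\Xi_i\to\Xi$ in $\operatorname{Hol}(\C_+)$. By the maximum principle, it is enough to work away from the poles of $G_s$. There, the elliptic determinants converge, $K_s$ converges in Hilbert--Schmidt norm, and $R_s$ converges strongly. So $\det_2(1-Y_s)$ converges.

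For fixed $r$, the term $y_s(K_s^r)$ converges as well. For fixed $n$, the limit superior of $\vol V_{n,r}(\alpha_i)$ is at most $\vol V_{n,2r}(\alpha)$. As $r\to0$, this tends to the volume of a set of periodic points, which is zero. By \eqref{e:cut}, $y(s)$ converges, and the claim follows.

The bounds of Proposition~\ref{p:Xi} are locally uniform in $\alpha$. Hence $e^{-\sigma t}\nu_i\to e^{-\sigma t}\nu$ as tempered distributions. Choosing the $\alpha_i$ nondegenerate, we see that $\nu$ vanishes on $(0,t_0)$ for every $\alpha\in\mathscr C$. Let $\nu^+$ be its part supported in $[t_0,\infty)$, and define $\log\zeta_\alpha(s)=\langle\nu^+/t,e^{-st}\rangle$ for $\Re s$ large. This function is continuous in $\alpha\in\mathscr C$. It satisfies \eqref{e:main}, with a polynomial $P$ whose degree is locally bounded in $\alpha$. So $e^{-P}$ is continuous in $\alpha$, and $\zeta_\alpha$ is continuous with values in $\operatorname{Hol}(\C_+)$. \qed

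\medskip
Since $\nu^+$ is supported in $[t_0,\infty)$, we have $\zeta_\alpha(\sigma)\to1$ as $\sigma\to+\infty$. Comparing \eqref{e:main} with Lemma~\ref{l:infinity}, we obtain
\begin{equation}\label{e:P0}
\Re P(0)=0\qquad\text{for every }\alpha\in\mathscr C.
\end{equation}

\subsection{The limit at zero}

\begin{lemm}\label{l:limit}
Let $\alpha\in\mathscr C$, and suppose that $K_s$ is holomorphic at $0$. Then $\Tr(\Pi K_0^r)$ has a limit as $r\to0$, and
\[
\lim_{s\to0^+}\det{}_2(1-Y_s)\,e^{-y(s)}=\det{}_2(1-\Pi K_0\Pi)\,\exp\Big(-\lim_{r\to0}\Tr(\Pi K_0^r)\Big).
\]
\end{lemm}

\begin{proof}
By \eqref{e:ergodic}, $Y_s\to\Pi K_0$ in Hilbert--Schmidt norm, and $\det_2(1-\Pi K_0)=\det_2(1-\Pi K_0\Pi)$. By \eqref{e:ybound}, we have $y(s)=y_s(K_0)+O(|s|)$ in a sector. For fixed $r$, the operator $K_0^r$ is smoothing, so
\[
y_s(K_0^r)=\Tr(sR_sK_0^r)\longrightarrow\Tr(\Pi K_0^r).
\]
In view of \eqref{e:cut}, it remains to prove that
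\begin{equation}\label{e:recurrence}
\lim_{r\to0}\ \limsup_{\sigma\downarrow0}\ \sigma\sum_{n\geq0}e^{-n\sigma}\vol V_{n,r}=0.
\end{equation}

By Birkhoff's theorem, for almost every $x$ the time averages of the orbit of $x$ converge weakly to an invariant probability measure $m_x$. Let $W_r(x)$ be the closed set $\varphi_{[-1,1]}(\overline B(x,r))$. If $x\in V_{n,r}$, then $\varphi_tx\in W_r(x)$ for all $t\in[n,n+1]$. By Fatou's lemma, the limit superior in \eqref{e:recurrence} is at most $\int_Mm_x(W_r(x))\,dx$. As $r\to0$, the integrand decreases to $m_x(\varphi_{[-1,1]}x)$. A finite invariant measure gives no mass to a segment of a nonperiodic orbit, and almost every $x$ is nonperiodic. This proves \eqref{e:recurrence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
If $E$ is acyclic, $D_0$ is invertible and $K_0=K$. By \eqref{e:F} and \eqref{e:CM},
\[
\frac{|F(0)|}{\det(\Delta_0)^2}=\frac{\det(\Delta_1)^{1/2}\det(\Delta_3)^{1/2}}{\det(\Delta_0)^2}=\tau(E)^{-1}.
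\]
We conclude by \eqref{e:Xi}, \eqref{e:main}, \eqref{e:P0} and Lemma~\ref{l:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
By ergodicity, almost every orbit is dense, so $\alpha\in\mathscr C$. Moreover $\Pi$ is the projector onto the constants.

The space $\mathcal F$ spanned by $1,\alpha,d\alpha,\alpha\wedge d\alpha$ is preserved by $d+d^*$ and by $c$, and so is $\mathcal F^\perp$. On $\mathcal F$,
\[
D_s\alpha=d\alpha+s,\qquad D_s(\alpha\wedge d\alpha)=s\,d\alpha.
\]
Since $b_1(M)=0$, the operator $D_0$ is invertible on $\mathcal F^\perp$. We have $K_s1=0$, and $f\,d\alpha\in\mathcal F^\perp$ when $f$ has mean zero. So $K_s$ is holomorphic at $0$. By \eqref{e:adjoint}, $\Pi K_0=0$. As $\Pi$ has rank one and $K_0^r\to K_0$ in norm, the limit in Lemma~\ref{l:limit} equals $1$.

On the odd part of $\mathcal F$, the operator $D_s^2$ has determinant $s^4$, and the eigenvalues of $\Delta$ are $0$ and $1$. Writing $\det'$ for the determinant with the zero eigenvalues removed, we get
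\[
\frac{|F(s)|}{|\det(\Delta_0+s^2)|^2}\sim|s|^{-2}\,\det{}'(\Delta_1)^{1/2}\det{}'(\Delta_0)^{-3/2}\qquad(s\to0).
\]
For a rational homology three-sphere, the Cheeger--M\"uller theorem reads
\[
\det{}'(\Delta_0)^{3/2}\det{}'(\Delta_1)^{-1/2}=\frac{\vol M}{|H_1(M;\Z)|}.
\]
With \eqref{e:main} and \eqref{e:P0}, this gives the result.
\end{proof}

\section{Nonpositive curvature, and an example}\label{s:examples}

\subsection{Proof of Theorem \ref{t:4}}

By the flat strip theorem, the closed geodesics of a given free homotopy class fill a set of dimension at most $2$ in $S\Sigma$. So the Liouville form $\alpha$ belongs to $\mathscr C$.

Write $g=e^{2u}g_0$ with $g_0$ hyperbolic, and set $g_\theta=e^{2\theta u}g_0$. If $\kappa\leq0$ is the curvature of $g$, that of $g_\theta$ is $e^{-2\theta u}(\theta e^{2u}\kappa-(1-\theta))$, which is negative for $0\leq\theta<1$. For these $\theta$, each nontrivial class contains exactly one closed geodesic. It is hyperbolic with positive eigenvalues, so \eqref{e:zeta} is the Euler product for $g_\theta$.

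The metrics $g_\theta$ are bi-Lipschitz to $g$, with constants tending to $1$ as $\theta\to1$. Hence, for $\Re s$ large, these products converge to the Euler product for $g$. After identifying the unit tangent bundles by rescaling, the Liouville forms converge in $C^\infty$. By Theorem~\ref{t:1}, the Euler product for $g$ is $\zeta_\alpha$, and it is holomorphic in $\C_+$.

Suppose now that $g$ is real analytic and $\rho$ is acyclic. By Theorem~\ref{t:2}, it suffices to show that $\Pi=0$. The zero set of $\kappa$ is an analytic set of dimension at most one. So the geodesics contained in it form a finite set of closed orbits. Their complement $\mathcal R\subset S\Sigma$ is open and connected, and $\pi_1(\mathcal R)\to\pi_1(S\Sigma)$ is onto.

We use Pesin's results on $\mathcal R$ \cite{Pe}, \cite[Ch.~12]{BP}. There, the stable and unstable horocycles form transverse continuous foliations, which are absolutely continuous, and almost every leaf is contracted by the flow in the future, respectively in the past. These facts allow one to apply Hopf's argument near every point of $\mathcal R$.

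Let $f$ be a continuous section of $E$. As $E$ is flat and unitary, the forward time averages of $f$ are parallel along the contracted stable leaves, and the backward ones along the unstable leaves. Both equal $\Pi f$ almost everywhere. In a flat local trivialization, Hopf's argument then shows that $\Pi f$ is locally constant almost everywhere on $\mathcal R$. So $\Pi f$ is a parallel section on $\mathcal R$. It extends to a parallel section on $S\Sigma$, which vanishes because $H^0(S\Sigma;E)=0$. Hence $\Pi=0$. \qed

\subsection{A contact flow which violates Fried's formula}\label{s:sol}

Let $A\in\mathrm{SL}_2(\Z)$ have eigenvalues $e^{\pm\lambda}$ with $\lambda>0$. Let $M$ be its mapping torus, with coordinate $z\in\R/\Z$ on the base and eigencoordinates $(x,y)$ on the fibres. The form
\[
\alpha=e^{\lambda z}dx+e^{-\lambda z}dy
\]
is a real analytic contact form on $M$, with Reeb field $X=\frac12(e^{-\lambda z}\partial_x+e^{\lambda z}\partial_y)$. The closed orbits form countably many Morse--Bott tori. Each of them has Fuller index zero, so $\zeta_\alpha\equiv1$.

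Let $E$ be the flat line bundle with holonomy $e^{i\theta}\neq1$ around the base. It is acyclic, and
\[
\tau(E)=\frac{|1-e^{i\theta}|^2}{|\det(1-e^{i\theta}A)|}=\frac{1-\cos\theta}{\cosh\lambda-\cos\theta}<1.
\]
So \eqref{e:fried} fails.

The invariant sections are spanned by the functions $f_k=e^{ikz}$, with $k\in\theta+2\pi\Z$ up to a choice of sign for $\theta$. We have $f_k\,d\alpha=d\beta$ with
\[
\beta=f_k\Big(\frac{\lambda\,e^{\lambda z}dx}{ik+\lambda}-\frac{\lambda\,e^{-\lambda z}dy}{ik-\lambda}\Big),\qquad\text{so that}\qquad\Lk f_k=\frac{\lambda^2}{k^2+\lambda^2}\,f_k.
\]
The product of the eigenvalues of $1-\Lk$ is therefore
\[
\prod_{k\in\theta+2\pi\Z}\frac{k^2}{k^2+\lambda^2}=\frac{1-\cos\theta}{\cosh\lambda-\cos\theta}=\tau(E),
\]
in agreement with Theorem~\ref{t:2}.

\begin{thebibliography}{DGRS}

\bibitem[Ar]{Ar} V.~I. Arnold, \emph{The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. 5 (1986).

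\bibitem[As]{As} M. Asaoka, \emph{Abundance of fast growth of the number of periodic points in 2-dimensional area-preserving dynamics}, Comm. Math. Phys. 356 (2017).

\bibitem[Ba]{Ba} M. Baillif, \emph{Kneading operators, sharp determinants, and weighted Lefschetz zeta functions in higher dimensions}, Duke Math. J. 124 (2004).

\bibitem[BR]{BR} V. Baladi, D. Ruelle, \emph{Sharp determinants}, Invent. Math. 123 (1996).

\bibitem[BP]{BP} L. Barreira, Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem[BL]{BL} S. Becker, B. Lawton, \emph{Counterexamples to the ordinary Fried conjecture near hyperbolic metrics}, arXiv:2610.22281.

\bibitem[BGV]{BGV} N. Berline, E. Getzler, M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem[CD]{CD} Y. Chaubet, N.~V. Dang, \emph{Dynamical torsion for contact Anosov flows}, Anal. PDE 17 (2024).

\bibitem[Ch]{Ch} J. Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. 109 (1979).

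\bibitem[DGRS]{DGRS} N.~V. Dang, C. Guillarmou, G. Rivi\`ere, S. Shen, \emph{The Fried conjecture in small dimensions}, Invent. Math. 220 (2020).

\bibitem[DZ1]{DZ1} S. Dyatlov, M. Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[DZ2]{DZ2} S. Dyatlov, M. Zworski, \emph{Ruelle zeta function at zero for surfaces}, Invent. Math. 210 (2017).

\bibitem[Fr1]{Fr1} D. Fried, \emph{Analytic torsion and closed geodesics on hyperbolic manifolds}, Invent. Math. 84 (1986).

\bibitem[Fr2]{Fr2} D. Fried, \emph{Lefschetz formulas for flows}, Contemp. Math. 58, Part III (1987).

\bibitem[Fu]{Fu} F.~B. Fuller, \emph{An index of fixed point type for periodic orbits}, Amer. J. Math. 89 (1967).

\bibitem[GLP]{GLP} P. Giulietti, C. Liverani, M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013).

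\bibitem[GS]{GS} I. Gohberg, E. Sigal, \emph{An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e}, Mat. Sb. 84 (1971).

\bibitem[Gu]{Gu} V. Guillemin, \emph{Lectures on spectral theory of elliptic operators}, Duke Math. J. 44 (1977).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[HT]{HT} T. Humbert, Z. Tao, \emph{Generic twisted Pollicott--Ruelle resonances and zeta function at zero}, arXiv:2602.12166.

\bibitem[Hu]{Hu} M. Hutchings, \emph{Zeta functions of dynamically convex Liouville domains}, preprint, 2024.

\bibitem[JZ]{JZ} M. J\'ez\'equel, J. Zung, \emph{Zeta functions and the Fried conjecture for smooth pseudo-Anosov flows}, arXiv:2409.17014.

\bibitem[KV]{KV} M. Kontsevich, S. Vishik, \emph{Determinants of elliptic pseudo-differential operators}, arXiv:hep-th/9404046.

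\bibitem[MS]{MS} H. Moscovici, R. Stanton, \emph{R-torsion and zeta functions for locally symmetric manifolds}, Invent. Math. 105 (1991).

\bibitem[Mu]{Mu} W. M\"uller, \emph{Analytic torsion and R-torsion of Riemannian manifolds}, Adv. Math. 28 (1978).

\bibitem[Pe]{Pe} Ya. Pesin, \emph{Geodesic flows on closed Riemannian manifolds without focal points}, Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977).

\bibitem[RS]{RS} D.~B. Ray, I.~M. Singer, \emph{R-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. 7 (1971).

\bibitem[Ru]{Ru} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994).

\bibitem[SM]{SM} H. S\'anchez-Morgado, \emph{R-torsion and zeta functions for analytic Anosov flows on 3-manifolds}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem[Sh]{Sh} S. Shen, \emph{Analytic torsion, dynamical zeta functions, and the Fried conjecture}, Anal. PDE 11 (2018).

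\end{thebibliography}

\end{document}
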